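\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1.1in,right=1.1in]{geometry}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{nota}[equation]{Notation}
\newcommand{\subsect}[1]{\refstepcounter{equation}\bigskip\noindent{\large\bf\theequation.\ #1.}\par\nopagebreak\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\Kr}{\widetilde K}
\newcommand{\ds}[1]{\langle #1\rangle}
\newcommand{\tate}{\langle t\rangle}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\rad}{\operatorname{rad}}

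\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\Large\bf The Nil part of the Whitehead group of $G\times\Z$}
\vspace{1ex}
\centerline{\Large\bf for every finite group $G$}
\vspace{4ex}
\begin{center}
\begin{minipage}{11cm}\footnotesize
{\bf Abstract:} Let $G$ be a finite group, and let $m$ be the quotient of $|G|$ by the product of its prime divisors. We show that the Bass Nil group $NK_1(\Z G)$ is the direct sum of countably infinitely many copies of each cyclic group whose order divides~$m$. Its isomorphism type therefore depends only on the order of $G$. This determines the Whitehead group of $G\times\Z^n$, for every $n$, in terms of $Wh(G)$, $\Kr_0(\Z G)$ and $K_{-1}(\Z G)$.\smallskip\par
{\bf Keywords:} Whitehead group, Nil group, Dennis--Stein symbol, curves on $K$-theory.\smallskip\par
{\bf MSC2020:} 19B28, 19D35, 19C20, 20C05.
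\end{minipage}
\end{center}

\section*{Introduction}

The Whitehead group of a group $\Gamma$ classifies the $h$-cobordisms on a closed manifold of dimension at least 5 with fundamental group $\Gamma$. For finite groups the general theory is found in Oliver's book~\cite{Ol}. Explicit answers have been obtained family by family, for instance for many abelian groups in~\cite{ADOS}, and for the (almost) extra-special $p$-groups of odd order by Bouc and Romero~\cite{BR}. These answers are sensitive to the structure of the group. The next groups to consider are the products $G\times\Z$ with $G$ finite, for which the Bass--Heller--Swan formula gives
$$Wh(G\times\Z)\cong Wh(G)\oplus\Kr_0(\Z G)\oplus NK_1(\Z G)\oplus NK_1(\Z G).$$
The first two terms are finitely generated. The {\em Nil group} $NK_1(\Z G)$ is not, unless it is zero~\cite{Fa}. Through the Farrell--Jones conjecture, it also enters the Whitehead groups of many other infinite groups.

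Few of these Nil groups have been computed. They vanish when $|G|$ is square-free, by work of Martin~\cite{Ma} and Harmon~\cite{Ha}, and Hambleton and L\"uck~\cite{HL} proved this one prime at a time. For the other abelian groups they are non-zero (\cite{Ma}, \cite{Ni}). Weibel~\cite{We2} computed them for the groups of order 4, and showed that for the dihedral group of order 8 the exponent is 2 or 4. Recently Chinburg, Pappas and Taylor~\cite{CPT} bounded the exponent of $NK_n(\Z G)$ for all $n$ and $G$. By a theorem of Lafont, Prassidis and Wang~\cite{LPW}, it follows that $NK_1(\Z G)$ is an infinite direct sum of copies of some finite abelian group, which these results do not identify.

In this paper we determine $NK_1(\Z G)$ for all finite groups. We write $X^{(\infty)}$ for the direct sum of countably infinitely many copies of $X$.

\begin{thmA}
Let $G$ be a finite group of order $\prod_p p^{v_p}$. Then
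$$NK_1(\Z G)\;\cong\;\bigoplus_{p}\ \bigoplus_{i=1}^{v_p-1}(\Z/p^i)^{(\infty)}.$$
\end{thmA}

So, unlike the torsion of $Wh(G)$, this group depends only on $|G|$. For example, it is $(\Z/2\oplus\Z/4)^{(\infty)}$ for each of the five groups of order 8, which settles the case left open by Weibel.

\begin{corB}
Let $G$ be a finite group of order $\prod_p p^{v_p}$, and let $n\geq1$. Then
$$Wh(G\times\Z^n)\cong Wh(G)\oplus\Kr_0(\Z G)^n\oplus K_{-1}(\Z G)^{\binom n2}\oplus\bigoplus_{p}\bigoplus_{i=1}^{v_p-1}(\Z/p^i)^{(\infty)}.$$
\end{corB}

We start from the comparison of $\Z_pG$ with a maximal order. It underlies the study of $Cl_1(\Z G)$ in~\cite{Ol}, and is applied to Nil groups in~\cite{CPT}. An identity for Dennis--Stein symbols, combined with Artin induction as in \cite{Ha}, \cite{HL} and~\cite{CPT}, shows that no other summands can occur. The resulting bound is an analogue of Ullom's bound for class groups~\cite{Ul}. The main work is to produce every summand. We use elements supported on the trivial representation, analogous to Swan modules, and we detect them by a congruence for curves on $K_2$ (Theorem~\ref{congruence}) modelled on the integral logarithm of Oliver and Taylor. The substitution $t\mapsto t^p$ then forces a cyclic summand of each order $p^i>2$. The summand $\Z/2$ escapes this argument, and we treat it separately according to the shape of a Sylow 2-subgroup.

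Section 1 collects the facts we need on Nil groups, symbols and curves. Section 2 gives the upper bound, and Section 3 the congruence. In Section 4 we construct the summands, first in the generic case (Theorem~\ref{generic}) and then in order 2 (Theorem~\ref{two}), and we deduce Theorem A and Corollary B.

\section{Preliminaries}

Throughout, $p$ is a prime, $\Z_p$ is the ring of $p$-adic integers, and $G$ is a finite group whose Sylow $p$-subgroups have order $p^v$. We write $K$-groups additively, and $K$-theory spectra are non-connective. The letter $V$ denotes the substitution $t\mapsto t^p$ and all the maps it induces.

\subsect{About Nil groups}

For a ring $\Lambda$, the group $NK_i(\Lambda)$ is the kernel of the map $K_i(\Lambda[t])\to K_i(\Lambda)$ given by $t\mapsto0$. It vanishes if $\Lambda$ is regular. Recall Karoubi's theorem (\cite{We3}, Section~V.7): if an integer $n$ is a non-zero-divisor in two rings, and a homomorphism between them is bijective modulo every power of $n$, then inverting $n$ gives a homotopy cartesian square in $K$-theory. For $n=|G|$ this yields
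\begin{equation}\label{primary}
NK_i(\Z G)\cong\bigoplus_{p\,\mid\,|G|}NK_i(\Z_pG).
\end{equation}
The group $NK_i(\Z_pG)$ is a $\Z_{(p)}$-module~\cite{We1}. We set $N(G)=NK_1(\Z_pG)$.

Let $\Lambda$ be a $\Z_p$-order in a semisimple $\Q_p$-algebra, and $M\supseteq\Lambda$ a maximal order. Let $\Lambda\tate$ be the $p$-adic completion of $\Lambda[t]$, and let $\Kr(\Lambda\tate)$ be the fiber of $K(\Lambda\tate)\to K(\Lambda)$. The rings $M$ and $\Lambda[1/p]=M[1/p]$ are regular. So Karoubi's theorem identifies $\Kr(M\tate)$ with $\Kr(\Lambda\tate[1/p])$, and $NK(\Lambda)$ with the fiber of $\Kr(\Lambda\tate)\to\Kr(M\tate)$. We get an exact sequence
\begin{equation}\label{sequence}
\Kr_2(\Lambda\tate)\to\Kr_2(M\tate)\stackrel{\partial}{\to}NK_1(\Lambda)\to\Kr_1(\Lambda\tate)\to\Kr_1(M\tate)\to NK_0(\Lambda)\to\Kr_0(\Lambda\tate).
\end{equation}
It commutes with $V$. For $\Lambda=\Z_pG$, it is natural for group homomorphisms and for restriction to subgroups.

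Suppose that $\Lambda$ is commutative. The ideal $\rad(\Lambda)\tate$ is radical, and $\Lambda\tate$ is complete for it, with quotient a product of polynomial rings over finite fields. So $\Kr_0(\Lambda\tate)=0$ and $\Kr_1(\Lambda\tate)=1+t\rad(\Lambda)\tate$, and likewise for $M$. Hence {\em $\partial$ is onto, and $NK_0(\Lambda)$ is the quotient of $1+t\rad(M)\tate$ by $1+t\rad(\Lambda)\tate$}.

\subsect{About Dennis--Stein symbols}

Let $B$ be a commutative ring. For $a,b\in B$ with $1-ab$ invertible, the symbol $\ds{a,b}\in K_2(B)$ satisfies
$$\ds{a,b}=-\ds{b,a},\qquad \ds{a,b}+\ds{a,c}=\ds{a,b+c-abc},\qquad \ds{a,bc}=\ds{ab,c}+\ds{ac,b}.$$
We call these relations (D1), (D2) and (D3). If $b$ is a unit, $\ds{a,b}$ is the Steinberg symbol $\{1-ab,b\}$. For a radical ideal $I$, the relative group $K_2(B,I)$ is presented by the symbols with an entry in $I$ and these relations. If $B$ is local, $K_2(B)$ is generated by Steinberg symbols. See \cite{We3}, Section~III.5. By (D1) and (D2), for $q\geq1$,
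\begin{equation}\label{multiple}
q\ds{a,b}=\Big\langle\sum_{k=1}^q(-1)^{k-1}\binom qk a^kb^{k-1},\;b\Big\rangle.
\end{equation}
In $\Lambda\tate$ or $\Lambda[[t]]$, with $\Lambda$ commutative, we set $du=\ds{(1-u)/t,\,t}$ for a unit $u$ with constant term 1. It becomes $\{u,t\}$ when $t$ is inverted. The map $d$ is a homomorphism by (D2), and $V(du)=p\,d(Vu)$ by (D3).

Given $\pi\in\rad(B)$, let $U^i\subseteq K_2(B)$ be generated by the $\ds{x,b}$ with $x\in\pi^iB$ and $b\in B$. It is the kernel of $K_2(B)\to K_2(B/\pi^i)$. If $B/\pi$ is a polynomial ring in $t$ over a finite field, then $U^1=K_2(B)$.

\begin{lem}\label{subring}
Let $i\geq1$, and let $H\supseteq U^{i+1}$ be a subgroup of $K_2(B)$. If $i=1$, assume that $H$ contains $\ds{x,\pi}$ for all $x\in\pi B$.
\begin{enumerate}
\item The elements $b$ such that $\ds{x,b}\in H$ for all $x\in\pi^iB$ form a subring of $B$.
\item Suppose that $\pi$ is nilpotent and that a subset $X$ generates the ring $B$, with $\pi\in X$ if $i=1$. Then $U^i$ is generated by the $\ds{x,b}$ with $x\in\pi^iB$ and $b\in X$.
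\end{enumerate}
\end{lem}
\begin{proof}
The set in Assertion 1 contains 1, and is closed under products by (D3). Let $x\in\pi^iB$. For any $y\in B$ we have $\ds{x,\pi^iy}=\ds{x\pi^i,y}+i\ds{xy\pi^{i-1},\pi}\in H$. Given $b,c\in B$, put $w=b+c-xbc$ and $z=xbc/(1-xw)\in\pi^iB$. Two uses of (D2) give
$$\ds{x,b+c}=\ds{x,w}+\ds{x,z}=\ds{x,b}+\ds{x,c}+\ds{x,z}.$$
So $b\mapsto\ds{x,b}$ is additive modulo $H$, which proves Assertion 1. Assertion 2 follows by descending induction on $i$.
\end{proof}

\begin{nota}\label{swan}
We set $R=\Z_p\tate$. The trivial representation makes $\Z_p$ a direct factor of any maximal order of $\Q_pG$. Restricting $\partial$ to this factor gives
$$S:\Kr_2(R)\longrightarrow N(G).$$
This map commutes with $V$, with restriction to subgroups, and with passage to quotient groups. {\em It vanishes on $U^v\cap\Kr_2(R)$}, where $\pi=p$. Indeed, let $\varepsilon$ be the idempotent of the trivial representation, and let $x\in p^vR$ and $b\in R$. Then $\varepsilon x$ and $b$ are central in $\Z_pG\tate$, and $\ds{\varepsilon x,b}$ maps to $\ds{x,b}$ in the trivial factor and to 0 in the others.
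\end{nota}

\subsect{About curves}

For a ring $\Lambda$, let $\C(\Lambda)$ be the $p$-completion of the spectrum $\operatorname{holim}_LK(\Lambda[t]/t^L,(t))$, and let $\C_i(\Lambda)$ be its homotopy groups. By Theorem A of~\cite{Mc}, which extends results of Hesselholt and of Betley and Schlichtkrull, it is naturally equivalent to the $p$-completion of $\Sigma TR(\Lambda)$. In particular $\C(\Z G)\simeq\C(\Z_pG)$.

\begin{lem}\label{TR}
The group $\C_1(\Z_pG)$ is torsion-free, and $\C_2(\Z_pG)$ is the sum of the images of the groups $\C_2(\Z_pA)$, for $A$ an abelian subgroup of $G$.
\end{lem}
\begin{proof}
All spectra are $p$-completed. Let $T=THH(\Z G)$. Recall from \cite{HM1} and \cite{HM2} that $TR$ is naturally a product of copies of the limit of the spectra $TR^n=T^{C_{p^{n-1}}}$, and that there are fiber sequences
$$T_{hC_{p^n}}\longrightarrow TR^{n+1}\longrightarrow TR^n.$$
All the homotopy groups involved are finitely generated $\Z_p$-modules, hence compact. So it is enough to prove the two statements for $\pi_0TR^n$ and $\pi_1TR^n$.

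The module $\pi_0T$ is free on the conjugacy classes of $G$. The module $\pi_1T=HH_1(\Z G)\otimes\Z_p$ is the sum of the groups $C_G(h)^{ab}\otimes\Z_p$, with $h$ running through these classes. Both are generated by images from abelian subgroups. We have $\pi_0(T_{hC_{p^n}})=\pi_0T$, and a natural exact sequence
$$\pi_1T\longrightarrow\pi_1(T_{hC_{p^n}})\longrightarrow\pi_0T/p^n\longrightarrow0.$$
The composite $\pi_0T\to\pi_0TR^{n+1}\to\pi_0T$ is multiplication by $p^n$, so the first map is injective. Therefore $\pi_0TR^{n+1}$ is an extension of $\pi_0TR^n$ by $\pi_0T$, and the sequence $\pi_1(T_{hC_{p^n}})\to\pi_1TR^{n+1}\to\pi_1TR^n\to0$ is exact. The same holds for each $A$, and both statements follow by induction on $n$.
\end{proof}

\begin{lem}\label{symbols}
Let $A$ be a finite abelian group. Then $K_2(\Z A[t]/t^L,(t))$ is generated by the images of $d(1-ht^n)$ and $\{1-ht^n,g\}$, for $g,h\in A$ and $1\leq n\leq L$.
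\end{lem}
\begin{proof}
By Lemma~\ref{subring}, with $\pi=t$ and $X=A\cup\{t\}$, it is generated by elements $du$ and $\{u,g\}$ with $u\in1+t\Z A[[t]]$. They depend only on $u$ modulo $t^{L+1}$, and modulo $t^{L+1}$ the group of such $u$ is generated by the $1-ht^n$.
\end{proof}

In $K_2(\Z[[t]])$, set $e_n=d(1-t^n)$ and $\eta_n=\{1-t^n,-1\}$. Then $2\eta_n=0$, and $ne_n=\ds{1,t^n}=0$. The group $K_2(\Z[t]/t^L,(t))$ has order $L!$, as was shown by Geller and Roberts (see also Theorem~A of~\cite{AGH}). By Lemma~\ref{symbols}, it is thus the direct sum of the groups $(\Z/n)e_n$ for $n\leq L$. We obtain a map
$$\C_2(\Z_p)\longrightarrow E:=\varprojlim_LK_2(\Z[t]/t^L,(t))\otimes\Z_p=\prod_{n\geq1}(\Z_p/n)\,e_n.$$
We denote by $\gamma_j:E\to\Z/p^j$ the coefficient of $e_{p^j}$. Every $u\in1+t\Z_p[[t]]$ is uniquely a product $\prod_n(1-t^n)^{\alpha_n(u)}$ with $\alpha_n(u)\in\Z_p$, and then $du=\sum_n\alpha_n(u)e_n$ in $E$.

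Let $F$ be the transfer along $V$. It acts on $K_2(\Z[[t]])$, and continuously on $E$. The group $K_2(\Z[[t]])$ embeds in $K_2(\Z((t)))$, so identities in it can be checked after inverting $t$. The norm of $t$ along $V$ is $(-1)^{p-1}t$, and the projection formula gives
\begin{equation}\label{FV}
FV=p,\qquad Ve_n=pe_{pn},\qquad Fe_{pn}=e_n+(p-1)\eta_n,\qquad F\eta_{pn}=p\eta_n.
\end{equation}
In particular $VE\subseteq pE$. When $p$ is odd, $\eta_n=0$ in $E$.

\section{An annihilator for $NK_0$ and $NK_1$}

We begin with cyclic groups. If $G$ is cyclic, then $\Z_pG$ is a product of rings $\OO[C_{p^v}]$, where $\OO$ is the ring of integers of an unramified extension of $\Q_p$.

\begin{nota}\label{conductor}
Let $\Lambda=\OO[C_{p^n}]$ be such a ring, with $n\geq1$, and let $g$ generate $C_{p^n}$. The maximal order is $M=\prod_{j=0}^n\OO_j$, where $\OO_j=\OO[\zeta_j]$ and $\zeta_j$ is a root of unity of order $p^j$. Let $\pi_j$ be a uniformizer of $\OO_j$. Set
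$$\mathfrak c_0=p^n\OO_0,\qquad \mathfrak c_j=p^{n-j}(\zeta_1-1)\OO_j\quad(j\geq1).$$
{\em The ideal $\mathfrak c_j$ of $M$ is contained in $\Lambda$.} Indeed, $\Lambda$ maps onto $\OO_j$. The ideal $\mathfrak c_0$ is generated by the sum of the elements of $C_{p^n}$, and for $j\geq1$ the ideal $\mathfrak c_j$ is generated by the product of $g^{p^{j-1}}-1$ with the sum of the powers of $g^{p^j}$.

Consequently {\em a symbol $\ds{x,b}$ with $x\in\mathfrak c_j\tate$ and $b\in\OO_j\tate$, viewed in $K_2(M\tate)$, comes from $K_2(\Lambda\tate)$}: it suffices to lift $b$ to $\Lambda\tate$.
\end{nota}

\begin{prop}\label{cyclic}
The groups $NK_0(\Lambda)$ and $NK_1(\Lambda)$ are annihilated by $q=p^{n-1}$.
\end{prop}
\begin{proof}
We claim that $\binom qk\pi_j^k\in\mathfrak c_j$ for $1\leq k\leq q$. Normalize valuations so that $p$ has valuation 1. If $k$ has valuation $a$, then $\binom qk$ has valuation $n-1-a$. For $j=0$ the claim follows from $k\geq a+1$. For $j\geq1$, put $r=a+1-j$. Then $\pi_j^k$ has valuation at least $p^r/(p-1)$, and $\mathfrak c_j$ has valuation $n-j+1/(p-1)$. So the claim follows from the inequality $p^r\geq1+r(p-1)$, which holds for every integer $r$.

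Let $x\in\pi_j\OO_j\tate$. By the claim, $(1+tx)^q\in1+t\mathfrak c_j\tate$, which proves the statement for $NK_0$. By the claim and (\ref{multiple}), $q\ds{x,b}$ comes from $K_2(\Lambda\tate)$ for every $b\in\OO_j\tate$. These symbols generate $K_2(\OO_j\tate)$, and $\partial$ is onto. This proves the statement for $NK_1$.
\end{proof}

\begin{thm}\label{upper}
If $v\geq1$, then $NK_0(\Z_pG)$ and $NK_1(\Z_pG)$ are annihilated by $p^{v-1}$.
\end{thm}
\begin{proof}
Let $i\in\{0,1\}$. The Grothendieck ring of $\Z_pG$-lattices acts on $NK_i(\Z_pG)$ by tensor product, and the permutation module $[G/C]$ acts as $\Ind_C^G\Res_C^G$. By Swan's theorem (\cite{CR}, Theorem 39.10), this ring is the ring of virtual characters of $\Q_pG$.

A projective lattice acts as zero. Indeed, tensoring with it sends every finitely generated $\Z_pG[t]$-module that is projective over $\Z_p[t]$ to a projective $\Z_pG[t]$-module. By resolution and homotopy invariance, $t\mapsto0$ identifies the $K_i$ of the category of these modules with $G_i(\Z_pG)$. So $NK_i(\Z_pG)$ maps to zero there.

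For a cyclic subgroup $C$ of $G$, let $b_C=\sum_D\mu(|D:C|)$, summed over the cyclic subgroups $D\supseteq C$. Artin's formula reads $|G|\cdot1=\sum_C|C|\,b_C\,[G/C]$. Put
$$\xi=\frac{|G|}p\cdot1-\sum_{p\,\mid\,|C|}\frac{|C|}p\,b_C\,[G/C].$$
Then $p\xi$ is a combination of the $[G/C]$ with $p\nmid|C|$, so it is a virtual projective character. Virtual projective characters form a direct summand of the character ring (\cite{Se}, Theorem 34). So $\xi$ is one of them, and it acts as zero. Each term of the sum also acts as zero, since $|C|/p$ annihilates $NK_i(\Z_pC)$ by Proposition~\ref{cyclic}. Hence $|G|/p$ annihilates the $\Z_{(p)}$-module $NK_i(\Z_pG)$.
\end{proof}

\section{A congruence for the curves of a $p$-group}

Let $P$ be a non-trivial $p$-group, and let $M$ be a maximal order of $\Q_pP$ containing $\Z_pP$. A right $\Q_pP$-module $W$ contains an $M$-lattice $Y$, unique up to isomorphism. The functor $Y\otimes_M-$ induces a map
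$$W_*:\C_2(M)\longrightarrow\C_2(\Z_p)\longrightarrow E,$$
which is additive in $W$ and commutes with $V$. By Swan's theorem, its composite with $\C_2(\Z_pP)\to\C_2(M)$ can be computed with any $\Z_pP$-lattice in $W$.

\begin{nota}\label{sigma}
Let $\rho=\rho_P$ be the regular representation, and let $\nu\equiv1\pmod p$ be the number of subgroups of order $p$ in $P$. We set
$$\sigma=\sigma_P=\sum_{|C|=p}[P/C]-\frac{\nu-1}p\,\rho,\qquad\varphi=\varphi_P=F\circ\rho_*-\sigma_*.$$
The character of $\sigma$ has value $|P|/p$ at the elements $g$ with $g^p=1$, and 0 elsewhere. We denote by $s$ the multiplicity of the trivial representation in $\sigma$. If $P$ is cyclic, then $s=1$.
\end{nota}

\begin{thm}\label{congruence}
The map $\varphi$ sends $\C_2(\Z_pP)$ into $\frac{|P|}pE$, except possibly when $p=2$ and $P$ is cyclic. In that case it sends it into $\frac{|P|}2E+\{y\in E\mid 2y=0\}$.
\end{thm}
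\begin{proof}
The statement can be checked modulo each power of $t$. By Lemmas~\ref{TR} and~\ref{symbols}, it is enough to evaluate $\varphi$ on
$$x=d(1-ht^n)\qquad\hbox{and}\qquad x=\{1-ht^n,g\},$$
where $g$ and $h$ commute. Let $A$ be the subgroup generated by $h$ in the first case, and by $g$ and $h$ in the second. If $A$ is trivial, then $x=0$ or $x=e_n$, and $\varphi(e_n)=|P|Fe_n-\frac{|P|}pe_n$. So we assume that $A\neq1$.

The restrictions of $\rho_P$ and $\sigma_P$ to $A$ are $|P:A|\rho_A$ and $|P:A|\sigma_A$. Thus $\varphi_P(x)=|P:A|\,\varphi_A(x)$, and it suffices to prove that {\em $2\varphi_A(x)=0$, and that $\varphi_A(x)=0$ if $A$ is not cyclic}. Let $\Omega=\{y\in A\mid y^p=1\}$ and $\bar A=A/\Omega$. Comparing characters gives
$$\sigma_A=\frac{|\Omega|}p\,\rho_{\bar A}.$$
Let $a$ be the order of $h$. The norm of $1-ht^n$ in the regular representation of $\ds h$ is $1-t^{na}$. So in the first case $\varphi_A(x)=Fe_{na}-e_{na/p}$, which is killed by 2 by (\ref{FV}).

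In the second case, put $r=|A|/a$ and write $g^r=h^c$. Over $\Z\ds h$, multiplication by $g$ on $\Z A$ is a monomial matrix of determinant $(-1)^{r-1}h^c$. So the transfer of $x$ to $\ds h$ is $\{1-ht^n,(-1)^{r-1}h^c\}$. After inverting $t$, the Steinberg relation gives $\{1-ht^n,h\}=-n\{1-ht^n,t\}$. Transferring to the trivial group, we get
\begin{equation}\label{transfer}
(\rho_A)_*(x)=-cn\,e_{na}+(r-1)\eta_{na}.
\end{equation}
The same formula applies to the image of $x$ over $\bar A$. There are three possibilities.
\begin{itemize}
\item If $h=1$, then $A$ is cyclic. Both $(\rho_A)_*(x)$ and $(\sigma_A)_*(x)$ are multiples of $\eta_n$, so $2\varphi_A(x)=0$.
\item If $h\neq1$ and $A$ is cyclic, then $\Omega\subseteq\ds h$, and the numbers $(a,r,c)$ become $(a/p,r,c)$ for $\bar A$. By (\ref{FV}) and (\ref{transfer}), $\varphi_A(x)$ is a multiple of $\eta_{na/p}$.
\item If $A$ is not cyclic, then $p$ divides $a$, $r$ and $c$. The group $\Omega$ has order $p^2$ and is generated by $h^{a/p}$ and $g^{r/p}h^{-c/p}$. So the numbers for $\bar A$ are $(a/p,r/p,c/p)$. As $p\eta_m=0$ in $E$ for all $m$, we find $(\sigma_A)_*(x)=-cn\,e_{na/p}$. As $p$ divides $c$, we also find $F(\rho_A)_*(x)=-cn\,e_{na/p}$. Hence $\varphi_A(x)=0$.\qedhere
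\end{itemize}
\end{proof}

\begin{cor}\label{functional}
Let $P$ be a Sylow $p$-subgroup of $G$. Let $1\leq i\leq v-1$ and $j\geq i$, with $j>i$ if $p=2$ and $P$ is cyclic. Then there is a homomorphism $f:N(G)\to\Z/p^i$ such that
\begin{enumerate}
\item $f(Vz)$ is divisible by $p$ for every $z\in N(G)$;
\item $f(S(y))=\gamma_j(Fy-sy)$ modulo $p^i$ for every $y\in\Kr_2(R)$.
\end{enumerate}
\end{cor}
\begin{proof}
The spectrum $NK(\Z_pP)$ is the fiber of $\Kr(\Z_pP\tate)\to\Kr(M\tate)$, so it maps to the fiber $\Phi$ of $\C(\Z_pP)\to\C(M)$. Consider the exact sequence
$$\C_2(\Z_pP)\longrightarrow\C_2(M)\longrightarrow\pi_1\Phi\longrightarrow\C_1(\Z_pP).$$
The group $N(P)$ is torsion, and the last term is torsion-free by Lemma~\ref{TR}. We therefore obtain a homomorphism $\Theta$ from $N(P)$ to the cokernel of the first map. It commutes with $V$, and $\Theta\circ\partial$ is induced by the natural map $\Kr_2(M\tate)\to\C_2(M)$.

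By Theorem~\ref{congruence}, the reduction of $\gamma_j\circ\varphi$ modulo $p^i$ is defined on this cokernel. Let $f$ be its composite with $\Theta\circ\Res^G_P$. We have $\varphi V=p\rho_*-V\sigma_*$ and $VE\subseteq pE$, which gives Assertion 1. On the trivial factor of $M$, the map $\rho_*$ is the natural map to $E$ and $\sigma_*$ is $s$ times this map, which gives Assertion 2.
\end{proof}

\section{Computing the Nil groups}

By Theorem~\ref{upper}, the group $N(G)$ has finite exponent, so it is a direct sum of cyclic groups. We now find the orders that occur.

\subsect{The summands of order greater than 2}

Set $q=p$ if $p$ is odd, and $q=4$ if $p=2$.

\begin{lem}\label{torsion}
There exists $w\in1+p^2tR$ such that $u_0=(1-pt)/w$ satisfies $q\,S(du_0)=0$.
\end{lem}
\begin{proof}
Put $u=1-pt$. We have $(1-u^q)/(1-u^{q/p})=pu'$ with $u'\in1+ptR$. For $p$ odd this follows from the binomial formula, and for $p=2$ we have $u'=1-2t+2t^2$. Let $R'$ be obtained from $R$ by inverting $p$, $t$ and $1-t$. Then $1-u$, $1-u^{q/p}$ and $1-u^q$ are units of $R'$. The Steinberg relations give $\{u,pt\}=0$ and $q\{u,pu'\}=0$. Hence
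$$q\,du=q\{u,u'\}$$
in $K_2(R')$. This equality already holds in $K_2(R)$. Indeed, in the three localization sequences the kernels are images of $K_2(\F_p[t])=0$ or of $K_2(\Q_p)$. The transfer from $K_2(\Q_p)$ is zero, because every class extends to the ambient $\Q_p$-algebra and the ideal is principal.

Take $\pi=p$. Let $k\in\{1,2\}$, $x\in p^2R$ and $y\in p^kR$. We claim that $\{1+x,1+y\}\in U^{k+2}$. This symbol is $\ds{x',1+y}$ with $x'\in p^2R$. By (D2) it equals $\ds{x',p^ky'}$, where $p^ky'=y/(1-x')$. By (D3) it is then $\ds{x'p^k,y'}+k\ds{x'y'p^{k-1},p}$. The first term lies in $U^{k+2}$. So does the second, by Lemma~\ref{subring} with $i=k+1$ and $H=U^{k+2}$, since every subring contains $p$.

Now $q\{u,u'\}$ equals $\{u^p,u'\}$ if $p$ is odd, and $\{u^2,u'^2\}$ if $p=2$. By the claim, $q\,du\in U^m$, where $p^m=p^2q$. Apply Assertion 2 of Lemma~\ref{subring} to $R/p^D$ with $D\geq\max(v,m)$ and $X=\{t\}$. It shows that $q\,du\in d(1+p^mtR)+U^D$. Finally $1+p^mtR=(1+p^2tR)^q$, and $S$ vanishes on $U^D\cap\Kr_2(R)$.
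\end{proof}

For $k\geq0$ we set $y_k=d(V^ku_0)\in\Kr_2(R)$. Then
\begin{equation}\label{ladder}
Vy_k=p\,y_{k+1}\qquad\hbox{and}\qquad qp^k\,S(y_k)=V^k\big(q\,S(y_0)\big)=0.
\end{equation}

\begin{lem}\label{unit}
Let $k\geq0$. Put $j=k+1$ if $p$ is odd. If $p=2$, put $j=k+2$ when $s$ is even, and $j=k+3$ when $s$ is odd. Then $\gamma_j(Fy_{k+1}-sy_{k+1})$ is prime to $p$.
\end{lem}
\begin{proof}
The series $w$ is a $p$-th power in $1+t\Z_p[[t]]$. So $\alpha_n=\alpha_n(u_0)$ is congruent modulo $p$ to
$$\alpha_n(1-pt)=\frac1n\sum_{m\mid n}\mu(n/m)\,p^m.$$
Thus $\alpha_1\equiv0$ and $\alpha_p\equiv-1$. For $p=2$, the numbers $\alpha_2,\alpha_4,\alpha_8$ have the parities of $1,3,30$.

In $E$ we have $y_k=\sum_n\alpha_ne_{np^k}$. By (\ref{FV}), $Fy_{k+1}-y_k$ is killed by 2. Its image under $\gamma_j$ is therefore zero if $p$ is odd, and even if $p=2$, since then $j\geq2$. Modulo $p$, the number in the statement is thus $\alpha_p-s\alpha_1$, $\alpha_4-s\alpha_2$ or $\alpha_8-s\alpha_4$ in the three respective cases. Each is non-zero.
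\end{proof}

\begin{thm}\label{generic}
If $2<p^i\leq p^{v-1}$, then $\Z/p^i$ is a direct summand of $N(G)$.
\end{thm}
\begin{proof}
Write $p^i=qp^k$, and let $j$ be as in Lemma~\ref{unit}. Then $j\geq i$, and $j>i$ if $p=2$ and $P$ is cyclic, because $s=1$ in that case. Let $f:N(G)\to\Z/p^i$ be given by Corollary~\ref{functional}. Then $f(S(y_{k+1}))$ is a generator.

Suppose that $N(G)$ has no summand $\Z/p^i$. In a direct sum of cyclic $p$-groups with no such summand, an element that is killed by $p$ and divisible by $p^{i-1}$ is divisible by $p^i$. By (\ref{ladder}) this applies to $p^{i-1}S(y_k)$. So $p^{i-1}S(y_k)=p^iz$ for some $z\in N(G)$. Applying $V$ gives
$$p^i\big(S(y_{k+1})-Vz\big)=0.$$
But $f(S(y_{k+1})-Vz)$ is a generator of $\Z/p^i$, since $f(Vz)$ is divisible by $p$. So $f$ is split surjective, a contradiction.
\end{proof}

\subsect{The summand of order 2}

From now on $p=2$, and $P$ is a Sylow 2-subgroup of $G$.

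\begin{thm}\label{two}
If $v\geq2$, then $\Z/2$ is a direct summand of $N(G)$.
\end{thm}

Suppose first that $v=2$. Take $i=1$ in Corollary~\ref{functional}, and take $j$ from Lemma~\ref{unit} with $k=0$. Then $f\neq0$. As $2N(G)=0$, the theorem holds in this case.

The case $v\geq3$ is covered by Propositions~\ref{nonabelian}, \ref{unequal} and~\ref{homocyclic}. In each of them we find an element killed by 2 that has non-zero image in some $\F_2$-vector space. Such an element generates a direct summand.

\begin{prop}\label{nonabelian}
Theorem~\ref{two} holds if $P$ is not an abelian group of rank at most $2$.
\end{prop}
\begin{proof}
The group $P$ has a quotient $H$ that is either $(C_2)^3$, or a 2-generated group with $|H'|=2$. In both cases $H$ has an abelian subgroup of index 2. So $K_1(\Z_2H)\to K_1(\Q_2H)$ is injective (\cite{Ol}, Corollary 7.2). Evaluation at $t=1$ therefore maps $N(H)$ to the cokernel of $K_2(\Z_2H)\to K_2(\Q_2H)$, compatibly with $\partial$. Let $\lambda:K_2(\Q_2H)\to\{\pm1\}$ be the product of the Hilbert symbols of $\Q_2$ over all characters $\chi:H\to\{\pm1\}$.

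We claim that $\lambda$ is trivial on $K_2(\Z_2H)$. It factors through $K_2(\Z_2H^{ab})$, which is generated by symbols $\{u,u'\}$. View the Frattini quotient $\bar H$ as an $\F_2$-vector space, and each $\chi$ as a linear form on it. For a unit $u=\sum u_gg$, put $\ell(u)=\sum u_g\bar g\in\bar H$. Modulo 2, the number $(\chi(u)-1)/2$ is an affine function of $\chi$ with linear part $\ell(u)$. The Hilbert symbol of two units $a,b$ of $\Z_2$ is $(-1)^{(a-1)(b-1)/4}$. So the exponent of $-1$ in $\lambda\{u,u'\}$ is the sum over all $\chi$ of a product of two affine functions. It is 0 if $\dim\bar H=3$, which proves the claim in that case. It is the determinant $\ell(u)\wedge\ell(u')$ if $\dim\bar H=2$.

In the second case, write $H'=\{1,z\}$, $I=(1-z)\Z_2H$ and $J=\rad(\Z_2H)$. The ring $B=\Z_2H/JI$ is an extension of $\Z_2H^{ab}$ by the central square-zero ideal $I/JI\cong\F_2$. So $K_1(B,I/JI)=1+I/JI$. The boundary map from $K_2(\Z_2H^{ab})$ to this group sends $\{u,u'\}$ to the commutator of lifts of $u$ and $u'$. As $gh-hg=(\bar g\wedge\bar h)(1-z)$ in $B$ for $g,h\in H$, this commutator is $1+(\ell(u)\wedge\ell(u'))(1-z)$. Hence $\lambda$ is the boundary map, and the claim follows.

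We obtain a homomorphism $N(G)\to N(P)\to N(H)\to\{\pm1\}$. The element $S(\{1-2t,-1\})$ is killed by 2, and its image is the Hilbert symbol $(-1,-1)=-1$.
\end{proof}

\begin{prop}\label{unequal}
Theorem~\ref{two} holds if $P\cong C_{2^n}\times C_{2^b}$ with $n>b\geq0$ and $n\geq2$.
\end{prop}
\begin{proof}
The automorphism group of $P$ is a 2-group. By Burnside's theorem $G$ has a normal 2-complement, so $C_{2^n}$ is a retract of $G$. We may thus assume that $G=C_{2^n}$, and that $n\geq3$, since the case $v=2$ is settled.

We use Notation~\ref{conductor} with $\OO=\Z_2$. Put $x=1-g$ and $m=2^{n-2}$. The rings $\OO_n$ and $\OO_{n-1}$ both map onto $B=\Lambda/(2,x^m)=\F_2[x]/x^m$. The difference of the two maps induced on $K_2$ vanishes on $\Kr_2(\Lambda\tate)$, so it defines a homomorphism $N(G)\to K_2(B[t])=K_2(B[t],(x))$. We compose it with the map $\ds{a,a'}\mapsto da\wedge da'/(1-aa')$ to the $\F_2$-vector space $\Omega^2_{B[t]}$ of K\"ahler 2-forms; this map respects (D1), (D2) and (D3).

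Let $\beta=\ds{x^{m-1}t,x}\in\Kr_2(\OO_n\tate)$. The image of $\partial\beta$ is $x^{m-1}dt\wedge dx$. It is non-zero, because $m$ is even and so $\Omega^1_B$ is free on $dx$.

It remains to show that $2\,\partial\beta=0$. The element $y=1+g+\dots+g^{2m-1}$ is congruent to $x^{2m-1}$ modulo 2. By (\ref{multiple}), $2\beta$ and $\ds{yt^2,x}$ have the same image in $K_2((\OO_n/2)[t])$. As $\mathfrak c_n=2\OO_n$, their difference in the factor $\OO_n$ comes from $K_2(\Lambda\tate)$. Moreover, the symbol $\ds{yt^2,x}\in K_2(\Lambda\tate)$ vanishes in the other factors of $M$, since $y=0$ in $\OO_j$ for $0<j<n$ and $x=0$ in $\OO_0$. So $2\beta$ comes from $K_2(\Lambda\tate)$.
\end{proof}

For the last case we need a divisibility criterion. Its proof follows the filtration method of Bloch and Kato~\cite{BK}.

\begin{lem}\label{AS}
Let $\OO$ be the ring of integers of a finite totally ramified extension of $\Q_2$, and let $z\in\Kr_2(\OO\tate)$. Suppose that $z(\theta)\in K_2(\OO[\theta])$ has trivial quadratic Hilbert symbol for every root of unity $\theta$ of odd order. Then $V^kz\in2\Kr_2(\OO\tate)$ for all large $k$.
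\end{lem}
\begin{proof}
Let $B=\OO\tate$, let $\pi$ be a uniformizer, and let $2\OO=\pi^e\OO$. We compute modulo $2K_2(B)$. The formula $\delta(u)=\ds{(1-u)/\pi,\pi}$ defines a homomorphism on $1+\pi B$. By (\ref{multiple}) and Hensel's lemma, $U^{2e+1}\equiv0$. So Lemma~\ref{subring}, applied to $B/\pi^{2e+1}$, shows that $K_2(B)$ is generated modulo 2 by elements $du$ and $\delta(u)$. We know that $V(du)\equiv0$.

Let $1\leq w<2e$. We claim that $V$ sends $\delta(1+\pi^wB)$ into $\delta(1+\pi^{w+1}B)$ modulo 2. It is enough to consider $u=1-\pi^wt^m$. If $w$ is odd, then $\delta(u)\equiv w\delta(u)=\ds{t^m,\pi^w}$. This is $-m\,du$ if $m>0$, and 0 if $m=0$, so $V\delta(u)\equiv0$. If $w$ is even, put $x=\pi^{w/2}t^m$. Then
$$Vu=1-x^2=(1-x)^2\Big(1+\frac{2x}{1-x}\Big),$$
and $2x$ is divisible by $\pi^{w+1}$. This proves the claim.

Hence $V^kz\equiv\delta(1+4a)$ for some $k$ and some $a\in B$. The elements of $1+4\pi B$ are squares, and so is $1+4(b+b^2)$ for $b\in B$. So only the class of $a$ in $\F_2[t]/\{b+b^2\}$ matters, and we may represent it by a polynomial $\bar a$ with no term of positive even degree.

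If $\theta$ is 0 or a root of unity of odd order, the Hilbert symbol of $\delta(1+4a)$ at $\theta$ is $(-1)^{\operatorname{Tr}\bar a(\bar\theta)}$, where the trace goes from the residue field to $\F_2$. It is also the symbol of $z(\theta^{2^k})$, which is trivial. Thus $\bar a(0)=0$, and all values of $\bar a$ on all finite extensions of $\F_2$ have trace zero. By Weil's bound for exponential sums, $\bar a$ cannot have odd degree. So $\bar a=0$.
\end{proof}

\begin{prop}\label{homocyclic}
Theorem~\ref{two} holds if $P\cong C_{2^n}\times C_{2^n}$ with $n\geq2$.
\end{prop}
\begin{proof}
Let $g,h$ be a basis of $P$, let $M$ be the maximal order of $\Q_2P$, and let $\bar P\cong C_4\times C_4$ be the quotient of $P$ by its fourth powers. There are six conjugate pairs of characters of order 4. Let $\lambda:K_2(M)\to\{\pm1\}$ be the product of the corresponding six quadratic Hilbert symbols of $\Q_2(i)$.

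It is known that $SK_1(\Z\bar P)$ has order 2, and that it is the cokernel of the map $K_2(\Z_2\bar P)\to(\mu_4)^6$ given by the quartic norm residue symbols (\cite{ADOS}; see also \cite{Ol}, Chapters 3 and 9). The six factors are permuted transitively by $\operatorname{Aut}(\bar P)$, so each of them maps onto this cokernel. Hence $\lambda$ is trivial on $K_2(\Z_2P)$. After evaluation at $t=1$, it defines a homomorphism $\lambda:N(P)\to\{\pm1\}$, invariant under $\operatorname{Aut}(P)$.

Put $c=2+h+h^{-1}$ and $\xi=\{1+ct,g\}\in\Kr_2(\Z_2P\tate)$. Let $\chi$ be a character of $P$, and $\theta$ a root of unity of odd order. We check that $(1+\chi(c)\theta,\chi(g))$ is a trivial quadratic Hilbert symbol. If $\chi$ has order at most 2, then $\chi(c)\in\{0,4\}$. The square root of the first entry then generates an unramified extension, and the second entry is a unit. Otherwise, consider the involution of $\Q_2(\chi,\theta)$ that fixes $\theta$ and inverts the values of $\chi$. The first entry lies in its fixed field, and the second has norm 1 to that field. So the symbol is trivial by the projection formula.

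By Lemma~\ref{AS}, we can write $V^k\xi=2x$ in $\Kr_2(M\tate)$, for some $k$ and $x$. Then $2\,\partial x=0$. The quadratic symbol of $x(1)$ is the quartic symbol of $2x(1)=\xi(1)$, so
$$\lambda(\partial x)=\prod_\chi\big(1+\chi(c),\chi(g)\big)_4,$$
the product being over the six pairs. For $u\in\Z_2^\times$ we have $(u,i)_4=(-1)^{(u^2-1)/8}$. The pair with $\chi(h)=1$ contributes $(5,i)_4=-1$. The pair with $\chi(h)=-1$ contributes 1. The four characters with $\chi(h)=i$ contribute $(3,1\cdot i\cdot i^2\cdot i^3)_4=1$. Thus $\lambda(\partial x)=-1$.

To pass to $G$, we show that $\lambda\circ\Ind_Q^P$ is trivial for every proper subgroup $Q$. We may assume that $Q$ is the kernel of a character $\psi$ of order 2. Let $\chi$ have order 4. If $\chi^2\neq\psi$, then $\chi$ and $\chi\psi$ lie in different pairs and agree on $Q$, so their contributions cancel. If $\chi^2=\psi$, then $\chi$ is rational on $Q$, and the quadratic symbol of $\Q_2(i)$ is trivial on $K_2(\Q_2)$.

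Now the element $y=\Ind_P^G\partial x$ is killed by 2, and the Mackey formula gives
$$\lambda(\Res^G_Py)=\lambda(\partial x)^{|N_G(P):P|}=-1.$$
This proves the proposition, and completes the proof of Theorem~\ref{two}.
\end{proof}

\subsect{Proofs of the main statements}

\begin{proof}[Proof of Theorem A]
By (\ref{primary}) and Theorem~\ref{upper}, the group $NK_1(\Z G)$ is a direct sum of groups $\Z/p^i$ with $1\leq i\leq v_p-1$. Each of these occurs, by Theorems~\ref{generic} and~\ref{two}. By Theorem C of~\cite{LPW}, a Nil group of a countable ring that has finite exponent is isomorphic to $H^{(\infty)}$ for some finite abelian group $H$. So each of them occurs countably infinitely often.
\end{proof}

\begin{proof}[Proof of Corollary B]
By Corollary 2 of~\cite{Da}, the group $K_1(\Z[G\times\Z^n])$ is the direct sum of the groups $K_{1-i}(\Z G)^{\binom ni}$ for $0\leq i\leq n$, and of countably many copies of the groups $NK_{1-i}(\Z G)$ for $0\leq i\leq n-1$, including at least one copy of $NK_1(\Z G)$. We have $K_j(\Z G)=0$ for $j\leq-2$ by~\cite{Ca}, and $NK_j(\Z G)=0$ for $j\leq-1$ by~\cite{FJ}. Dividing by the units $\pm\gamma$ with $\gamma\in G\times\Z^n$ replaces $K_1(\Z G)$ by $Wh(G)$, and $K_0(\Z G)$ by $\Kr_0(\Z G)$. Finally, by Theorem~\ref{upper}, the countable group $NK_0(\Z G)$ is a direct sum of groups $\Z/p^i$ with $i\leq v_p-1$. Its copies are therefore absorbed by the group of Theorem A.
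\end{proof}

\end{document}
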